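# The differential of causal functions on non-smooth spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Lorentzian counterpart of Cheeger's differentiability theorem. Consider a globally hyperbolic, timelike non-branching metric measure spacetime with the timelike measure contraction property $\mathsf{TMCP}(K,N)$ in both time directions. We show that it has a measurable cotangent bundle of rank at most $N$. Every causal function has a unique differential, which gives its first order expansion along almost every geodesic and along every test plan. The fibres carry hyperbolic norms, and the norm of the differential is the maximal weak subslope. The spacetime is infinitesimally Minkowskian exactly when these norms come from quadratic forms. For this class of spaces, this answers the question that motivates Gigli's theory of hyperbolic Banach spaces. The bound on the rank is sharp, and it can fail when geodesics branch.

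We assume no auxiliary distance, doubling condition or Poincaré inequality. Their role is taken by the rate–distortion function of the causal order.

## 1 Introduction

### 1.1 Motivation and overview

On a doubling metric measure space with a Poincaré inequality, Lipschitz functions have differentials in a finite dimensional bundle. Moreover, the minimal weak upper gradient, which is defined by testing against curves, equals the pointwise slope. These two theorems of Cheeger [Ch] are at the origin of the calculus on spaces with Ricci curvature bounded from below [G18].

The Lorentzian theory has its spaces [KS] and its Ricci bounds [CM]. It also has the *modulus* of the differential: Beran, Braun, Calisti, Gigli, McCann, Ohanyan, Rott and Sämann [Oc] associate to a causal function $f$ its maximal weak subslope $|\mathrm df|$, and use it to define infinitesimal Minkowskianity. The differential itself is missing. Gigli [G25] gives the search for it as a reason to develop hyperbolic Banach spaces. He expects cotangent bundles with fibres of this kind, and with Minkowskian fibres in the infinitesimally Minkowskian case.

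When a manifold is given in advance, $|\mathrm df|$ can be compared with the classical differential. See [Oc] for smooth metrics and [Ry] for continuous ones. Causal Sobolev spaces are studied further in [BGMV]. To the best of our knowledge, neither of Cheeger's theorems had a counterpart under synthetic Ricci bounds.

The Riemannian route goes from measure contraction to doubling and the Poincaré inequality [vR], and then to maximal functions and covering theorems. In Lorentzian signature this route is not available:

i) There is no distance, so there are no balls and no Lipschitz functions. Causal functions can be discontinuous, and they form a cone rather than a vector space.

ii) Causal diamonds are a poor substitute for balls. Already in Minkowski space, boosts make them arbitrarily thin. See [CGS] for a study of their doubling properties.

We give arguments that use only the order, the time separation and the measure.

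### 1.2 Main results

Let $(M,\ell,\mathfrak m)$ be globally hyperbolic and satisfy $\mathsf{TMCP}(K,N)$ in both time directions. Assume that almost every pair $x\ll y$ is joined by a unique geodesic $\gamma^{xy}$. Uniqueness is automatic if geodesics do not branch, so timelike non-branching $\mathsf{TCD}^e_p(K,N)$ spaces are covered. The precise assumptions are in Section 2.1.

Our **first main result** is the existence of the differential, see Theorem 3.5. Up to a null set, $M$ is a countable union of Borel sets $U_i$, each with a chart $\varphi_i:M\to\mathbb R^{n_i}$ whose components are causal, and
$$n_i\le N.$$
Every causal function $f$ has a differential $\mathrm df$ such that, for a.e. $x\in U_i$ and a.e. $y\gg x$,
$$f(\gamma^{xy}_t)=f(x)+\mathrm df(x)\big(\varphi_i(\gamma^{xy}_t)-\varphi_i(x)\big)+o(t).$$
The corresponding chain rule holds along every test plan and determines $\mathrm df$. The charts push $\mathfrak m$ to absolutely continuous measures, as in the conjecture of Cheeger proved in [DMR]. Where $n_i=N$, they can be taken to be homeomorphisms onto compact subsets of $\mathbb R^N$.

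Our **second main result** computes the maximal weak subslope by a pointwise formula, see Corollary 4.6:
$$|\mathrm df|(x)=\operatorname*{ess\,inf}_{y\gg x}\ \lim_{t\downarrow0}\frac{f(\gamma_t^{xy})-f(x)}{\ell(x,\gamma_t^{xy})}\qquad\mathfrak m\text{-a.e.}$$
Thus the calculus of [Oc], defined through all test plans, is determined by the geodesics between generic pairs of points.

Our **third main result** describes the fibres, see Theorems 5.1 and 5.2. The tangent and cotangent spaces carry dual cones with dual hyperbolic norms. The norm of $\mathrm df$ is $|\mathrm df|$, and the norm of the velocity of a curve is its causal speed. The spacetime is infinitesimally Minkowskian if and only if the cotangent norm comes from a quadratic form. In that case the fibre is Minkowski space exactly when the norm vanishes on the boundary of its cone.

Defining charts through derivatives along curves is an idea of Eriksson-Bique and Soultanis [ES], in the line of Bate's work [Ba]. To obtain absolute continuity we use the theorems of Alberti–Marchese [AM] and De Philippis–Rindler [DR], as in [DMR]. The identification of the speed is modelled on metric differentiation [CKS].

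The dimension bound and the second result need new arguments. For the former we compare measure contraction with Lebesgue densities in the target of the chart. For the latter we study the least mutual information of a pair of uniformly distributed points that are causally ordered with probability $1-\delta$. This is a rate–distortion function in Shannon's sense, see [KD] for its use as a notion of dimension. We show that pairs which nearly attain it have geodesic interpolations of bounded entropy. This fact replaces the covering arguments.

### 1.3 Some directions of further research

Our results leave the following points open.

i) The expansion of $f$ holds along almost every geodesic issuing from $x$. We do not prove an expansion that is uniform over a neighbourhood of $x$.

ii) In the infinitesimally Minkowskian case, we do not know whether uniqueness of geodesics forces the norm to vanish on the boundary of the cone. Without uniqueness it does not, see Example 6.2.

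iii) We prove that charts are injective only in the top dimension. It is natural to ask whether $\mathsf{TCD}(K,N)$ gives injectivity in every dimension.

## 2 Spacetimes, geodesics and test plans

### 2.1 Setting

Let $M$ be a Polish space and $\mathfrak m$ a Radon measure on it with full support. Let $\ell:M^2\to\{-\infty\}\cup[0,\infty)$ satisfy $\ell(x,x)=0$ and $\ell(x,y)+\ell(y,z)\le\ell(x,z)$. We write $x\le y$ if $\ell(x,y)\ge0$ and $x\ll y$ if $\ell(x,y)>0$. We put $\ell_+:=\max\{\ell,0\}$ and
$$I^+(x):=\{y:x\ll y\},\qquad I^-(x):=\{y:y\ll x\},\qquad I(p,q):=I^+(p)\cap I^-(q).$$
A **geodesic** from $x$ to $y\gg x$ is a continuous curve $\gamma:[0,1]\to M$ with these endpoints and with $\ell(\gamma_s,\gamma_t)=(t-s)\ell(x,y)$ for $s\le t$.

**Assumption 2.1** (Globally hyperbolic geodesic spacetime).

i) The relation $\le$ is a closed partial order, $\ell_+$ is continuous, and the sets $\{z:x\le z\le y\}$ are compact.

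ii) Every $x$ is in the closure of $I^+(x)$ and in that of $I^-(x)$.

iii) Every pair $x\ll y$ is joined by a geodesic.

Fix a countable dense set $P\subset M$. The sets $I(p,q)$ with $p,q\in P$ are open and relatively compact, and they cover $M$. If $x\not\le y$, then any $p\in P\cap I^-(x)$ close enough to $x$ satisfies $p\not\le y$. Hence the sets $I^+(p)$, $p\in P$, separate points, and so they generate the Borel $\sigma$-algebra.

For $t\in(0,1)$ let $Z_t(A,B)$ be the set of points $\gamma_t$, where $\gamma$ is a geodesic from a point of $A$ to a point of $B$. By concatenation, for $x\ll y$ we have
$$Z_t(x,y)=\{z:\ \ell(x,z)=t\ell(x,y),\ \ell(z,y)=(1-t)\ell(x,y)\}.$$
It follows that $Z_t(x,A)$ is compact for $A\subset I^+(x)$ compact, and similarly for $Z_t(A,y)$.

**Definition 2.2** (Measure contraction). Let $K\in\mathbb R$, $N\in[1,\infty)$ and $\kappa:=\sqrt{N\max\{-K,0\}}$. We say that $\mathsf{TMCP}(K,N)$ holds in both time directions if, for $t\in(0,1)$, $\theta>0$ and $A$ compact,
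$$\begin{aligned}\mathfrak m(Z_t(x,A))&\ge t^Ne^{-\kappa(1-t)\theta}\,\mathfrak m(A)&&\text{whenever }0<\ell(x,\cdot)\le\theta\text{ on }A,\\ \mathfrak m(Z_t(A,y))&\ge(1-t)^Ne^{-\kappa t\theta}\,\mathfrak m(A)&&\text{whenever }0<\ell(\cdot,y)\le\theta\text{ on }A.\end{aligned}\tag{2.1}$$

This follows from the condition $\mathsf{TMCP}^e(K,N)$ of [CM] for the spacetime and its time reversal, and hence from $\mathsf{TCD}^e_p(K,N)$. Indeed, apply the entropy inequality to the uniform measure on $A$, and use Jensen's inequality together with $\sinh(ta)\ge te^{-(1-t)a}\sinh a$.

Let $D$ be the set of pairs $x\ll y$ joined by exactly one geodesic, denoted $\gamma^{xy}$. A pair is in $D$ if and only if $Z_t(x,y)$ is a singleton for all rational $t$. By compactness, the diameter of $Z_t(x,y)$ is upper semicontinuous in $(x,y)$, and $(x,y)\mapsto\gamma^{xy}_t$ is continuous on $D$. Thus $D$ and the map $(x,y,t)\mapsto\gamma_t^{xy}$ are Borel.

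**Assumption 2.3.** $\mathsf{TMCP}(K,N)$ holds in both time directions, and $\mathfrak m\otimes\mathfrak m$-a.e. pair $x\ll y$ belongs to $D$.

*Assumptions 2.1 and 2.3 are in force until the end of Section 5.*

Put $D_y:=\{x:(x,y)\in D\}$, and call $y$ **good** if $D_y$ has full measure in $I^-(y)$. By Fubini's theorem, a.e. $y$ is good.

**Remark 2.4** (Non-branching). Suppose that geodesics which agree on an initial interval coincide. Then (2.1) already implies that every $y$ is good. This is known, and we recall the argument. The compact sets $A_\delta:=\{x\ge p:\ell(x,y)\ge\delta\}$ satisfy $Z_t(A_\delta,y)\subset D_y\cap A_{(1-t)\delta}$, by concatenation and non-branching. Letting $t\downarrow0$ in (2.1) gives $\mathfrak m(D_y\cap A_\delta)\ge\mathfrak m(A_\delta)$. ∎

### 2.2 Generic geodesics

For $x\in D_y$ write $\Phi^y_t(x):=\gamma^{xy}_t$. By concatenation, if $s<1$ then $\Phi_s^y(x)\in D_y$, and the geodesic from this point to $y$ is the rescaled restriction of $\gamma^{xy}$ to $[s,1]$.

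**Lemma 2.5.** *For $E\subset M$ Borel, $t\in(0,1)$ and $\theta>0$ we have*
$$\mathfrak m\{y:(x,y)\in D,\ \ell(x,y)\le\theta,\ \gamma_t^{xy}\in E\}\le t^{-N}e^{\kappa\theta}\,\mathfrak m(E)\qquad\forall x,\tag{2.2}$$
$$\mathfrak m\{x:(x,y)\in D,\ \ell(x,y)\le\theta,\ \gamma_t^{xy}\in E\}\le(1-t)^{-N}e^{\kappa t\theta}\,\mathfrak m(E)\qquad\forall y.\tag{2.3}$$

*Proof.* If $A$ is a compact subset of the set in (2.2), then $Z_t(x,A)\subset E$. Now use (2.1) and inner regularity. The proof of (2.3) is the same. $\square$

Let $y$ be good, $p\ll y$ and $A:=I(p,y)$. Then $\Phi_t^y$ maps $A\cap D_y$ into itself for $t<1$, and (2.3) gives
$$(\Phi^y_t)_*(\mathfrak m|_A)\le(1+Ct)\,\mathfrak m|_A\qquad\text{for }t\le\tfrac12.\tag{2.4}$$
Here $C$ depends only on $K$, $N$ and an upper bound for $\ell(p,y)$.

**Lemma 2.6** (Generic points are interior points). *Let $y$ be good and $E\subset D_y$ Borel. Then $\mathfrak m(E)=0$ if and only if $\Phi^y_s(x)\notin E$ for a.e. $(x,s)\in D_y\times(0,1)$.*

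*Proof.* The 'only if' follows from (2.3). Conversely, for a.e. $s$ the map $\Phi_s^y$ sends almost all of $A=I(p,y)$ into $A\setminus E$. By (2.4) we get $\mathfrak m(A)\le(1+Cs)\mathfrak m(A\setminus E)$. Let $s\downarrow0$ and vary $p\in P$. $\square$

### 2.3 Causal functions along curves

We recall some notions from [Oc]. A **causal function** is a Borel function $f:M\to\mathbb R$ such that $x\le y$ implies $f(x)\le f(y)$. We only consider real valued ones. They are bounded on each $I(p,q)$. An example is $u_p:=\ell_+(p,\cdot)$.

A **test plan** is a probability measure $\pi$ on left continuous non-decreasing curves $\gamma:[0,1]\to M$ such that the law of $\gamma_t$ is at most $C\mathfrak m$ for all $t$, for some constant $C$. Conditioning on a set of curves of positive probability produces a test plan. So does restricting to a subinterval and rescaling. We say that a property holds **along test plans** if it holds for $\pi\otimes\mathcal L^1$-a.e. $(\gamma,t)$, for every test plan $\pi$.

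The **causal speed** is $|\dot\gamma_t|:=\liminf_{h\downarrow0}\ell(\gamma_t,\gamma_{t+h})/h$. It is a limit for a.e. $t$ [Oc]. A Borel function $G:M\to[0,\infty]$ is a **weak subslope** of $f$ if every test plan satisfies
$$\int\big(f(\gamma_1)-f(\gamma_0)\big)\,\mathrm d\pi\ge\iint_0^1G(\gamma_t)|\dot\gamma_t|\,\mathrm dt\,\mathrm d\pi.\tag{2.5}$$
The $\mathfrak m$-a.e. maximal weak subslope is denoted $|\mathrm df|$.

**Lemma 2.7.** *The following are equivalent:*

a) *$G$ is a weak subslope of $f$.*

b) *Inequality (2.5) holds for all test plans concentrated on curves in a single set $I(p,q)$.*

c) *$(f\circ\gamma)'(t)\ge G(\gamma_t)|\dot\gamma_t|$ along test plans.*

*Proof.* The implication a)$\Rightarrow$b) is trivial. The implication c)$\Rightarrow$a) holds because $f\circ\gamma$ is monotone.

Assume b) and let $\pi$ be a test plan. By conditioning and restriction, $\pi$-a.e. $\gamma$ satisfies $f(\gamma_b)-f(\gamma_a)\ge\int_a^bG(\gamma_t)|\dot\gamma_t|\,\mathrm dt$ for all rational $a<b$ and $p,q\in P$ such that $\gamma_a,\gamma_b\in I(p,q)$. A left continuous curve has at most countably many discontinuities. Near any other time it stays in some $I(p,q)$. Lebesgue's differentiation theorem gives c). $\square$

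For $(x,y)\in D$ we define the **radial derivative**
$$\partial f(x,y):=\lim_{t\downarrow0}\frac{f(\gamma_t^{xy})-f(x)}t,$$
whenever the limit exists and is finite. For every $(x,y)\in D$ and a.e. $s$ we have
$$(f\circ\gamma^{xy})'(s)=\frac{\partial f(\gamma_s^{xy},y)}{1-s},\qquad \ell(x,y)=\frac{\ell(\gamma_s^{xy},y)}{1-s}.\tag{2.6}$$
By Lemma 2.6, for every good $y$ the derivative $\partial f(x,y)$ therefore exists for a.e. $x\ll y$.

A map $F:M\to\mathbb R^k$ is called **causal** if its components are, and $\partial F$ is defined componentwise.

**Lemma 2.8** (From test plans to radial derivatives). *Let $F:M\to\mathbb R^k$ be causal. Let $T\subset M\times\mathbb R^k\times[0,\infty)$ be Borel and invariant under $(x,v,r)\mapsto(x,\lambda v,\lambda r)$ for $\lambda>0$. Assume that $(\gamma_t,(F\circ\gamma)'(t),|\dot\gamma_t|)\in T$ along test plans. Then, for every good $y$,*
$$(x,\partial F(x,y),\ell(x,y))\in T\qquad\text{for a.e. }x\ll y.$$

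*Proof.* Let $x$ be uniformly distributed in $I(p,y)$ and let $b<1$. By (2.3), the law of $t\mapsto\gamma^{xy}_{bt}$ is a test plan. By (2.6), the conclusion thus holds at the point $\Phi_s^y(x)$ for a.e. $(x,s)$. Apply Lemma 2.6. $\square$

## 3 The differential of a causal function

### 3.1 Independent functions

We need a standard construction of essential ranges. The set valued maps built from it are measurable by the projection theorem, and we always choose Borel versions.

**Lemma 3.1.** *Let $(X_\alpha,V_\alpha)$ be any family of random variables in $M\times\mathbb R^k$, where each $X_\alpha$ has a law absolutely continuous with respect to $\mathfrak m$. There are a Borel set $S\subset M\times\mathbb R^k$ with closed sections $S_x$ and a countable set of indices $\mathcal A$ such that:*

i) *$V_\alpha\in S_{X_\alpha}$ almost surely, for every $\alpha$.*

ii) *If $T$ is Borel with closed sections and $V_\alpha\in T_{X_\alpha}$ almost surely for every $\alpha\in\mathcal A$, then $S_x\subset T_x$ for a.e. $x$.*

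*Proof.* For a rational open ball $O\subset\mathbb R^k$, let $E_{\alpha,O}$ be the set where the measure $\mathbb P(X_\alpha\in\cdot\,,V_\alpha\in O)$ has positive density. Let $E_O$ be the essential union of these sets over $\alpha$. It is the union of countably many of them, and we let $\mathcal A$ collect the indices used as $O$ varies. Define $S$ as the complement of $\bigcup_O(M\setminus E_O)\times O$. Then i) holds.

For ii), the set $\{x:T_x\cap O=\emptyset\}$ meets $E_{\alpha,O}$ in a null set for each $\alpha\in\mathcal A$. Hence it meets $E_O$ in a null set, and $S_x\cap O=\emptyset$ at almost all of its points. $\square$

Let $F:M\to\mathbb R^k$ be causal. Apply the lemma to the variables $(\gamma_t,(F\circ\gamma)'(t))$ under $\pi\otimes\mathcal L^1$, as $\pi$ ranges over test plans, and let $V^F_x$ be the span of $S_x$. Then $V^F$ is the a.e. smallest Borel field of subspaces such that
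$$(F\circ\gamma)'(t)\in V^F_{\gamma_t}\qquad\text{along test plans}.$$

**Definition 3.2.** We say that $F$ is **independent** on a Borel set $U$ if $V_x^F=\mathbb R^k$ for a.e. $x\in U$.

### 3.2 The dimension bound

We use the following published results.

**Theorem 3.3** ([AM, §2.6 and Theorem 1.1], [DR, Theorem 1.14]). *For each finite measure $\nu$ on $\mathbb R^k$ there is a Borel field of subspaces $V(\nu,z)$, the decomposability bundle, with the following properties.*

i) *Let $(E_\alpha)$ be a measurable family of $1$-rectifiable sets such that $\int\mathcal H^1|_{E_\alpha}\,\mathrm d\alpha$ is finite and absolutely continuous with respect to $\nu$. Then for a.e. $\alpha$ and $\mathcal H^1$-a.e. $z\in E_\alpha$, the tangent line to $E_\alpha$ at $z$ is contained in $V(\nu,z)$.*

ii) *If $V(\nu,z)=\mathbb R^k$ for $\nu$-a.e. $z$, then $\nu$ is absolutely continuous with respect to $\mathcal L^k$.*

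In ii), the result of [AM] gives that Lipschitz functions are differentiable $\nu$-a.e., and that of [DR] then gives absolute continuity.

**Proposition 3.4.** *Let $F:M\to\mathbb R^k$ be causal and independent on a relatively compact Borel set $U$ of positive measure. Then:*

i) *$F_*(\mathfrak m|_U)$ is absolutely continuous with respect to $\mathcal L^k$.*

ii) *$k\le N$.*

iii) *If $k=N$, then almost all of $U$ is covered by countably many Borel sets on which $F$ is injective.*

*Proof.* i) Put $\nu:=F_*(\mathfrak m|_U)$ and let $\pi$ be a test plan. By conditioning we can assume that $|F(\gamma_1)-F(\gamma_0)|$ is bounded. For a curve $\gamma$ put $c:=F\circ\gamma$, and let $T_\gamma$ be the set of times at which $\gamma_t\in U$ and $c'(t)$ exists and is not zero.

The components of $c$ are monotone, so $c$ is injective on $T_\gamma$. Also, $T_\gamma$ is a countable union of sets on which $c$ is Lipschitz. Thus $E_\gamma:=c(T_\gamma)$ is $1$-rectifiable, its tangent at $c(t)$ is spanned by $c'(t)$ for a.e. $t\in T_\gamma$, and the area formula gives
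$$\mathcal H^1|_{E_\gamma}=c_*\big(|c'|\,\mathcal L^1|_{T_\gamma}\big).$$
Since $\pi$ is a test plan, the finite measure $\int\mathcal H^1|_{E_\gamma}\,\mathrm d\pi$ is absolutely continuous with respect to $\nu$.

By Theorem 3.3 i), along test plans we have $(F\circ\gamma)'(t)\in V(\nu,F(\gamma_t))$ whenever $\gamma_t\in U$. The minimality of $V^F$ gives $\mathbb R^k=V^F_x\subset V(\nu,F(x))$ for a.e. $x\in U$. We conclude by Theorem 3.3 ii).

ii) Let $\Omega\supset U$ be open and relatively compact, and let $\mathcal O$ be a countable base for its topology with $\Omega\in\mathcal O$. For $O\in\mathcal O$ put $\nu_O:=F_*(\mathfrak m|_O)$. These measures may have singular parts. Still, the limit
$$\vartheta_O(z):=\lim_{r\downarrow0}r^{-k}\nu_O(B_r(z))$$
exists and is finite for $\mathcal L^k$-a.e. $z$. By i), it does so at $z=F(x)$ for a.e. $x\in U$.

Fix such an $x$, for which moreover $\partial F(x,y)$ exists for a.e. $y\gg x$. There are $L,t_0>0$ and a Borel set $B$ with $0<\mathfrak m(B)<\infty$ such that all $y\in B$ satisfy
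$$(x,y)\in D,\qquad\ell(x,y)\le L,\qquad|F(\gamma^{xy}_t)-F(x)|<Lt\quad\text{for }0<t<t_0.$$
Let $x\in O\in\mathcal O$. Applying (2.2) to $E:=O\cap F^{-1}(B_{Lt}(F(x)))$ we get
$$\mathfrak m\{y\in B:\gamma_t^{xy}\in O\}\le t^{-N}e^{\kappa L}\,\nu_O(B_{Lt}(F(x))).$$
The left hand side tends to $\mathfrak m(B)$, because geodesics are continuous. Therefore
$$\liminf_{r\downarrow0}r^{-N}\nu_O(B_r(F(x)))\ge c(x)>0,\tag{3.1}$$
where $c(x)$ does not depend on $O$. Since $\vartheta_O(F(x))$ is finite, we must have $k\le N$.

iii) Disintegrate $\mathfrak m|_\Omega=\int\mathfrak m_z\,\mathrm d\nu_\Omega(z)$ along $F$. Then $\nu_O$ has density $\mathfrak m_z(O)$ with respect to $\nu_\Omega$, so $\vartheta_O(z)=\mathfrak m_z(O)\vartheta_\Omega(z)$ for $\mathcal L^N$-a.e. $z$. By i) and (3.1), for a.e. $x\in U$ and all $O\ni x$ in $\mathcal O$,
$$\mathfrak m_{F(x)}(O)\ge c(x)/\vartheta_\Omega(F(x))>0.$$
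Hence $x$ is an atom of $\mathfrak m_{F(x)}$. It follows that the Borel sets
$$\big\{x\in U\cap O:\ \mathfrak m_{F(x)}(\{x\})>\tfrac12\mathfrak m_{F(x)}(O)\big\},\qquad O\in\mathcal O,$$
cover almost all of $U$. Each of them contains at most one point of each fibre of $F$. $\square$

### 3.3 Charts

**Theorem 3.5** (The differential). *There are countably many disjoint Borel sets $U_i$ covering almost all of $M$, integers $1\le n_i\le N$ and causal maps $\varphi_i:M\to\mathbb R^{n_i}$ such that the following hold.*

i) *For every causal $f$ there are Borel maps $\mathrm df:U_i\to(\mathbb R^{n_i})^*$, unique up to null sets, such that along test plans*
$$(f\circ\gamma)'(t)=\mathrm df(\gamma_t)\big((\varphi_i\circ\gamma)'(t)\big)\qquad\text{whenever }\gamma_t\in U_i.\tag{3.2}$$

ii) *For $x\in U_i$ put $\log_xy:=\partial\varphi_i(x,y)$. For every causal $f$, every good $y$ and a.e. $x\ll y$,*
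$$f(\gamma^{xy}_t)=f(x)+t\,\mathrm df(x)(\log_xy)+o(t)\qquad\text{as }t\downarrow0.$$

iii) *$(\varphi_i)_*(\mathfrak m|_{U_i})$ is absolutely continuous with respect to $\mathcal L^{n_i}$.*

iv) *If $n_i=N$, then $U_i$ is compact and $\varphi_i|_{U_i}$ is a homeomorphism onto its image.*

*Proof.* Let $B$ be a Borel set of positive measure. By Proposition 3.4 there is a largest $n\ge0$ such that some causal $\varphi:M\to\mathbb R^n$ is independent on a relatively compact set $U\subset B$ of positive measure. Moreover $n\le N$.

Let $f$ be causal. By maximality, $V_x^{(\varphi,f)}\ne\mathbb R^{n+1}$ for a.e. $x\in U$. By the minimality of $V^\varphi$, the projection of $V_x^{(\varphi,f)}$ to the first $n$ coordinates contains $V_x^\varphi=\mathbb R^n$. Thus $V_x^{(\varphi,f)}$ is the graph of a linear form $\mathrm df(x)$, and (3.2) holds on $U$. If two fields of covectors satisfy (3.2), the kernel of their difference contains $V^\varphi_x=\mathbb R^n$ for a.e. $x\in U$. This proves uniqueness.

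An exhaustion argument now gives the sets $U_i$ and i). Item ii) follows from Lemma 2.8 applied to $(\varphi_i,f)$. Since $\partial u_p(x,y)\ge\ell(x,y)>0$ for $p\ll x$, it also shows that $n_i\ge1$. Item iii) is Proposition 3.4 i). For iv), subdivide $U_i$ using Proposition 3.4 iii) and Lusin's theorem. $\square$

For $x\in U_i$ we put $T_xM:=\mathbb R^{n_i}$ and let $T_x^*M$ be its dual. If $\gamma_t\in U_i$, the **velocity** of $\gamma$ is $\gamma'_t:=(\varphi_i\circ\gamma)'(t)\in T_{\gamma_t}M$.

**Remark 3.6** (Calculus rules). Uniqueness in (3.2) transfers the rules of one variable calculus to $\mathrm d$. We have $\mathrm d(af+bg)=a\,\mathrm df+b\,\mathrm dg$ for $a,b\ge0$. We have $\mathrm d(\psi\circ f)=\psi'(f)\,\mathrm df$ for non-decreasing $\psi\in C^1(\mathbb R)$. Also, $\mathrm df=\mathrm dg$ a.e. on $\{f=g\}$.

If two charts $\varphi,\tilde\varphi$ overlap, then the differential of each in the other chart gives mutually inverse matrices a.e. on the overlap. The bundles are therefore independent of the atlas. ∎

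## 4 Geodesics detect the maximal weak subslope

The aim of this section is the following statement.

**Theorem 4.1.** *Let $f$ be causal and $G:M\to[0,\infty]$ Borel. Assume that*
$$f(y)-f(x)\ge\ell(x,y)\int_0^1G(\gamma_s^{xy})\,\mathrm ds\qquad\text{for a.e. }(x,y)\in D.\tag{4.1}$$
*Then $G$ is a weak subslope of $f$.*

One would like to replace short arcs of the curves of a test plan by generic geodesics. The difficulty is that these geodesics might concentrate on small sets, where the merely measurable function $G$ is not controlled. We rule this out by an entropy estimate.

### 4.1 The rate–distortion function of the causal order

Let $H(\alpha|\beta)$ be the relative entropy of probability measures, and let $\mathsf I(X;Y)$ be the mutual information of two random variables. We use the following standard facts, see e.g. [Gr].

- Relative entropy does not increase when both measures are pushed forward by the same map.
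- If $\beta'\le C\beta$, then $H(\alpha|\beta)\le H(\alpha|\beta')+\log C$.
- If $X$ has law $\mu$, then $H(\mathrm{law}(X,Z)|\mu\otimes\mu)=\mathsf I(X;Z)+H(\mathrm{law}(Z)|\mu)$.
- If $X,Y$ are conditionally independent given $Z$, then $\mathsf I(X;Y)\le\min\{\mathsf I(X;Z),\mathsf I(Z;Y)\}$.
- For every Borel set $E$ we have $\alpha(E)\log(1/\beta(E))\le H(\alpha|\beta)+\log2$.

Fix a non-empty set $W=I(p,q)$ and put $\mu:=\mathfrak m|_W/\mathfrak m(W)$.

**Definition 4.2.** A **stationary pair** is a pair $(X,Y)$ of random points, each with law $\mu$. Its **defect** is $\mathbb P(X\not\le Y)$. For $\delta\in(0,1]$ we put
$$R(\delta):=\inf\{\mathsf I(X;Y):\ (X,Y)\text{ stationary pair with defect}\le\delta\}.$$

The function $R$ is non-negative and non-increasing.

**Lemma 4.3.** *There is $C$ such that $R(\delta)\le N\log(1/\delta)+C$ for all $\delta\in(0,1]$.*

*Proof.* Fix a compact set $B\subset I^+(q)$ of positive measure. For good $y\in B$ put $A_y:=I(p,y)\supset W$. Both $\mathfrak m(A_y)$ and $\ell(p,y)$ are bounded uniformly in $y$. Thus (2.4) holds on $A_y$ with a constant $C_0\ge1$ independent of $y$. Let $0<t\le\frac12$. The map $\Phi_t^y$ sends $(A_y\setminus W)\cap D_y$ into $A_y\setminus W$, so (2.4) gives
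$$\mathfrak m\{x\in W:\Phi^y_t(x)\notin W\}\le C_0t\,\mathfrak m(A_y\setminus W)\le Ct.\tag{4.2}$$

Let $X$ have law $\mu$, let $Y$ be independent of $X$ and uniform in $B$, and let $\Pi$ be the law of $(X,\gamma_t^{XY})$. Put
$$\Pi':=(1+C_0t)^{-1}\,\Pi|_{W\times W}.$$
This measure is concentrated on $\{x\le y\}$. By (2.4) its marginals $\Pi'_1,\Pi'_2$ are at most $\mu$. By (2.2) we have $\Pi'\le Ct^{-N}\mu\otimes\mu$. By (4.2) its mass is $1-d$ with $t/C\le d\le Ct$.

It follows that
$$\Pi'+d^{-1}(\mu-\Pi_1')\otimes(\mu-\Pi_2')$$
is the law of a stationary pair with defect at most $Ct$. Its density with respect to $\mu\otimes\mu$ is at most $Ct^{-N}+d^{-1}\le C't^{-N}$. Thus $R(Ct)\le\log(C't^{-N})$ for small $t$, and the claim follows by monotonicity. $\square$

**Lemma 4.4** (Good scales). *For $\varepsilon\in(0,1)$ there are a constant $C_\varepsilon$ and a sequence $h_j\downarrow0$ such that $R(\varepsilon h_j)\le R(2h_j)+C_\varepsilon$.*

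*Proof.* Put $C_\varepsilon:=(N+1)\log(2/\varepsilon)$. If the claim fails, there is $\delta_0$ with $R(\varepsilon\delta/2)>R(\delta)+C_\varepsilon$ for all $\delta\le\delta_0$. Iterating gives $R((\varepsilon/2)^j\delta_0)\ge j(N+1)\log(2/\varepsilon)$ for all $j$. This contradicts Lemma 4.3. $\square$

For $x,y\in W$ and $s\in(0,1)$, let $z_s(x,y)$ be $\gamma^{xy}_s$ if $(x,y)\in D$, and $y$ otherwise. This point lies in $W$. We always have $z_s(x,y)\le y$, and we have $x\le z_s(x,y)$ whenever $x\le y$.

**Proposition 4.5** (Almost optimal pairs do not focus). *Let $(X,Y)$ be a stationary pair with defect at most $\delta$, and put $Z:=z_s(X,Y)$. Then*
$$H(\mathrm{law}(Z)|\mu)\le\mathsf I(X;Y)-R(\delta)+\log C_s,\qquad C_s:=1+s^{-N}e^{\kappa\ell(p,q)}.$$

*Proof.* By (2.2), the map $(x,y)\mapsto(x,z_s(x,y))$ pushes $\mu\otimes\mu$ to a measure that is at most $C_s\,\mu\otimes\mu$. Therefore
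$$\mathsf I(X;Z)+H(\mathrm{law}(Z)|\mu)=H(\mathrm{law}(X,Z)|\mu\otimes\mu)\le\mathsf I(X;Y)+\log C_s.$$
It remains to prove that $\mathsf I(X;Z)\ge R(\delta)$. The pair $(X,Z)$ need not be stationary, so we resample its endpoint. Let $\tilde Y$ be conditionally independent of $X$ given $Z$, and such that $(Z,\tilde Y)$ has the law of $(Z,Y)$.

Then $\tilde Y$ has law $\mu$, and $Z\le\tilde Y$ almost surely. Hence
$$\mathbb P(X\not\le\tilde Y)\le\mathbb P(X\not\le Z)\le\delta.$$
So $(X,\tilde Y)$ is a stationary pair with defect at most $\delta$, and $R(\delta)\le\mathsf I(X;\tilde Y)\le\mathsf I(X;Z)$. $\square$

### 4.2 From geodesics to test plans

*Proof of Theorem 4.1.* By Lemma 2.7 it suffices to prove (2.5) for a test plan $\pi$ concentrated on curves in $W=I(p,q)$. Let $\mu_t$ be the law of $\gamma_t$, and choose $c\in(0,1)$ with $c\mu_t\le\mu$ for all $t$. Put
$$\Delta:=\int\big(f(\gamma_1)-f(\gamma_0)\big)\,\mathrm d\pi,\qquad a:=f(q)-f(p).$$
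Fix $L>0$ and $\varepsilon\in(0,1)$, and put $G_L:=\min\{G,L\}$. Below, $h$ runs through the sequence of Lemma 4.4.

**Step 1: a stationary pair that follows $\pi$.** We first define a pair $(X,X')$.

- With probability $c$, draw $(\gamma,t)$ from $\pi\otimes\mathcal L^1$ and put $X:=\gamma_t$ and $X':=\gamma_{t+h\ (\mathrm{mod}\ 1)}$.
- With probability $1-c$, draw $X$ from $(1-c)^{-1}(\mu-c\int_0^1\mu_t\,\mathrm dt)$ and put $X':=X$.

This pair is stationary. The relation $X\le X'$ can fail only in the first case, and only when $t\ge1-h$. So the defect is at most $h$, and
$$\mathbb E\big(f(X)-f(X')\big)_+\le ch\Delta.\tag{4.3}$$

Next we add a small random step. Choose $Y$, conditionally independent of the previous variables given $X'$, such that $(X',Y)$ is stationary, has defect at most $\varepsilon h$, and satisfies $\mathsf I(X';Y)\le R(\varepsilon h)+1$. Then $(X,Y)$ is stationary with defect at most $2h$, and
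$$\mathsf I(X;Y)\le R(\varepsilon h)+1\le R(2h)+C_\varepsilon+1.\tag{4.4}$$
Put $Z_s:=z_s(X,Y)$. By Proposition 4.5,
$$H(\mathrm{law}(Z_s)|\mu)\le C_\varepsilon+1+\log C_s,\tag{4.5}$$
and this bound does not depend on $h$.

**Step 2: the interpolation stays close to $X$.** We claim that for every $s\in(0,1)$ and every bounded Borel function $g$,
$$\mathbb E|g(Z_s)-g(X)|\to0\qquad\text{as }h\to0.\tag{4.6}$$
Let first $g$ be the indicator of $E=I^+(p')$ with $p'\in P$. If $X\le Y$ and $g(Z_s)\ne g(X)$, then $X\notin E$ and $Y\in E$. By stationarity,
$$\mathbb P(X\notin E,\ Y\in E)=\mathbb P(X\in E,\ Y\notin E)\le2h.$$
So the expectation in (4.6) is at most $4h$.

The bounded functions satisfying (4.6) form an algebra containing the constants. By (4.5), the laws of $Z_s$ are absolutely continuous with respect to $\mu$, uniformly in $h$. Hence this algebra is closed under bounded pointwise convergence. The sets $I^+(p')$ generate the Borel $\sigma$-algebra, so the monotone class theorem proves the claim.

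**Step 3: conclusion.** The variables $f(X)$ and $f(Y)$ have the same mean. Using (4.3) and the bound on the defect of $(X',Y)$, we get
$$\mathbb E\big(f(Y)-f(X)\big)_+=\mathbb E\big(f(X)-f(Y)\big)_+\le ch\Delta+a\varepsilon h.$$
By (4.4), the law of $(X,Y)$ is absolutely continuous with respect to $\mu\otimes\mu$. Thus (4.1) gives, almost surely,
$$\big(f(Y)-f(X)\big)_+\ge\ell_+(X,Y)\int_0^1G_L(Z_s)\,\mathrm ds.$$
The reverse triangle inequality gives
$$\ell_+(X,Y)/h\ \ge\ \eta:=\min\{\ell_+(X,X')/h,\ L\}\,\mathbf 1_{\{X'\le Y\}}.$$
Combining these three inequalities,
$$c\Delta+a\varepsilon\ge\mathbb E[\eta\,G_L(X)]-L\int_0^1\mathbb E|G_L(Z_s)-G_L(X)|\,\mathrm ds.$$
The last integral tends to zero by (4.6) and dominated convergence. Moreover,
$$\mathbb E[\eta\,G_L(X)]\ge c\iint_0^{1-h}G_L(\gamma_t)\min\Big\{\frac{\ell(\gamma_t,\gamma_{t+h})}h,\ L\Big\}\,\mathrm dt\,\mathrm d\pi-L^2\varepsilon h.$$
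Fatou's lemma now yields
$$c\Delta+a\varepsilon\ge c\iint_0^1G_L(\gamma_t)\min\{|\dot\gamma_t|,L\}\,\mathrm dt\,\mathrm d\pi.$$
Letting $\varepsilon\downarrow0$ and then $L\uparrow\infty$ we obtain (2.5). $\square$

**Corollary 4.6** (The maximal weak subslope is the radial slope). *Every causal function $f$ satisfies*
$$|\mathrm df|(x)=\operatorname*{ess\,inf}_{y\gg x}\frac{\partial f(x,y)}{\ell(x,y)}\qquad\text{for a.e. }x.$$

*Proof.* Let $G(x)$ be the right hand side. Then $\partial f(x,y)\ge G(x)\ell(x,y)$ for a.e. $(x,y)\in D$. By Lemma 2.6 and (2.6), for a.e. $(x,y)\in D$ and a.e. $s$,
$$(f\circ\gamma^{xy})'(s)\ge G(\gamma_s^{xy})\,\ell(x,y).$$
Integrating in $s$ gives (4.1), so $G$ is a weak subslope by Theorem 4.1.

Conversely, by Lemmas 2.7 and 2.8, any weak subslope $G'$ satisfies $\partial f(x,y)\ge G'(x)\ell(x,y)$ for a.e. $(x,y)\in D$. Hence $G'\le G$ a.e. $\square$

## 5 Hyperbolic norms on the fibres

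### 5.1 Cones, norms and speed

We use the word 'cone' as in convex geometry. A closed convex cone without lines is a wedge in the terminology of [G25]. A **hyperbolic norm** on it is a non-negative, positively homogeneous and superadditive function.

Apply Lemma 3.1, in each chart, to the variables $(x,\mathrm df(x))$ as $f$ ranges over causal functions. We obtain a countable family $\mathcal F$ of causal functions such that
$$C_x^*:=\overline{\{\mathrm df(x):f\in\mathcal F\}}\subset T_x^*M$$
has the following property: every causal $f$ satisfies $\mathrm df(x)\in C_x^*$ for a.e. $x$. Up to null sets, enlarging $\mathcal F$ does not change $C_x^*$. So we can assume that $\mathcal F$ contains the components of the charts and the functions $u_p$ for $p\in P$, and is closed under non-negative rational combinations.

Let $C_x\subset T_xM$ be the dual cone of $C_x^*$. For $\omega\in C_x^*$ and $v\in C_x$ define
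$$\|\omega\|^*_x:=\operatorname*{ess\,inf}_{y\gg x}\frac{\omega(\log_xy)}{\ell(x,y)},\qquad\|v\|_x:=\inf\{\omega(v):\ \omega\in C_x^*,\ \|\omega\|_x^*\ge1\}.$$

**Theorem 5.1** (Hyperbolic structure of the fibres). *For a.e. $x$, the sets $C_x^*$ and $C_x$ are closed convex cones with non-empty interior and without lines. The functions $\|\cdot\|^*_x$ and $\|\cdot\|_x$ are finite hyperbolic norms on them, and each is the dual of the other. Moreover:*

i) *Every causal $f$ satisfies $|\mathrm df|(x)=\|\mathrm df(x)\|_x^*$ for a.e. $x$.*

ii) *Along test plans we have $\gamma_t'\in C_{\gamma_t}$ and $\|\gamma'_t\|_{\gamma_t}=|\dot\gamma_t|$.*

iii) *For every good $y$ we have $\|\log_xy\|_x=\ell(x,y)$ for a.e. $x\ll y$.*

*Proof.* The set $C_x^*$ is a closed convex cone. It contains the differentials of the components of $\varphi_i$, which form a basis, so it has non-empty interior. By (3.2), velocities along test plans lie in $C_{\gamma_t}$. The independence of $\varphi_i$ then shows that $C_x$ spans $T_xM$. Thus neither cone contains a line, and both have non-empty interior.

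Let $\Sigma_x$ be the essential range of $y\mapsto\log_xy/\ell(x,y)$. By Theorem 3.5 ii) it is a non-empty closed subset of $C_x$, and
$$\|\omega\|_x^*=\inf_{v\in\Sigma_x}\omega(v).\tag{5.1}$$
So $\|\cdot\|_x^*$ is a finite, upper semicontinuous hyperbolic norm. It is concave, hence continuous in the interior of $C_x^*$. For $\omega_0$ in the interior, monotonicity and upper semicontinuity give
$$\|\omega+\varepsilon\omega_0\|_x^*\downarrow\|\omega\|_x^*\qquad\text{as }\varepsilon\downarrow0,\quad\text{for all }\omega\in C_x^*.\tag{5.2}$$

Item i) follows from Corollary 4.6 and Theorem 3.5 ii). The reverse triangle inequality gives $|\mathrm du_p|\ge1$ a.e. on $I^+(p)$. Hence $\|\cdot\|_x^*$ is not identically zero, and $\|\cdot\|_x$ is a finite hyperbolic norm. By (5.1) we have $\|v\|_x\ge1$ on $\Sigma_x$. Together with the definition of $\|\cdot\|_x$, this gives $\|\omega\|^*_x=\inf\{\omega(v):\|v\|_x\ge1\}$.

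We turn to ii). By i) and Lemma 2.7, along test plans we have
$$\omega(\gamma_t')\ge\|\omega\|^*_{\gamma_t}|\dot\gamma_t|$$
for all $\omega=\mathrm df(\gamma_t)$ with $f\in\mathcal F$. By density and (5.2) this extends to all $\omega\in C^*_{\gamma_t}$. Thus $\|\gamma'_t\|_{\gamma_t}\ge|\dot\gamma_t|$.

For the opposite inequality put
$$w(t):=\inf\{(u_p\circ\gamma)'(t):\ p\in P,\ p\ll\gamma_t\}.$$
Since $\|\mathrm du_p\|^*\ge1$ a.e. on $I^+(p)$, we have $\|\gamma_t'\|_{\gamma_t}\le w(t)$ along test plans. For $a<b$ and $p\in P$ with $p\ll\gamma_a$,
$$\int_a^bw\,\mathrm dt\le u_p(\gamma_b)-u_p(\gamma_a)\le\ell(p,\gamma_b).$$
Letting $p\to\gamma_a$ gives $\int_a^bw\,\mathrm dt\le\ell(\gamma_a,\gamma_b)$. Hence $w(t)\le|\dot\gamma_t|$ for a.e. $t$, and ii) is proved. Item iii) follows from ii) and Lemma 2.8. $\square$

### 5.2 The infinitesimally Minkowskian case

Following [Oc], the spacetime is **infinitesimally Minkowskian** if all causal $f,g$ satisfy
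$$2|\mathrm d(f+g)|^2+2|\mathrm df|^2=|\mathrm dg|^2+|\mathrm d(2f+g)|^2\qquad\mathfrak m\text{-a.e.}\tag{5.3}$$
Polarization of hyperbolic norms is discussed in [Oc] and [KO]. In finite dimensions there is a short direct argument.

**Theorem 5.2** (The metric tensor). *The spacetime is infinitesimally Minkowskian if and only if there is a Borel field $\mathsf g^*_x$ of symmetric bilinear forms on $T_x^*M$ such that, for a.e. $x$,*
$$(\|\omega\|_x^*)^2=\mathsf g_x^*(\omega,\omega)\qquad\text{for all }\omega\in C_x^*.$$
*In this case, for a.e. $x$, the form $\mathsf g_x^*$ is unique and has exactly one positive eigenvalue, and the following are equivalent:*

a) *$\|\cdot\|^*_x$ vanishes on the boundary of $C_x^*$.*

b) *$\mathsf g^*_x$ has signature $(+,-,\dots,-)$ and $C_x^*$ is its closed future cone.*

*Proof.* If $\mathsf g^*$ exists, then (5.3) follows from Theorem 5.1 i).

Conversely, assume (5.3) and put $Q:=(\|\cdot\|_x^*)^2$. Applying (5.3) to $f,g\in\mathcal F$ and using continuity, for a.e. $x$ we get
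$$Q(\beta+2\alpha)-2Q(\beta+\alpha)+Q(\beta)=2Q(\alpha)\qquad\text{for all }\alpha,\beta\in\operatorname{int}C_x^*.$$
Fix an interior point $\omega_0$ and mollify this identity in $\beta$ near $\omega_0$. Calling $\tilde Q$ the mollified function, and replacing $\alpha$ with $t\alpha$, we get
$$\tilde Q(\omega_0+2t\alpha)-2\tilde Q(\omega_0+t\alpha)+\tilde Q(\omega_0)=2t^2Q(\alpha).$$
Letting $t\downarrow0$ shows that $2Q(\alpha)=\mathrm D^2\tilde Q(\omega_0)(\alpha,\alpha)$. So $Q$ agrees with a quadratic form in the interior of $C_x^*$, and by (5.2) on all of it. The form is determined by its values on the differentials of the chart components and on their pairwise sums. Hence it is unique and Borel in $x$.

A non-negative concave function that is not identically zero is positive at interior points, so $Q(\omega_0)>0$. The concavity of $\sqrt Q$ at $\omega_0$ shows that $\mathsf g_x^*$ is negative semidefinite on the orthogonal complement of $\omega_0$. Thus there is exactly one positive eigenvalue.

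Clearly b) implies a). Assume a), and consider the open convex cone
$$\mathcal K:=\{\omega:\ \mathsf g^*_x(\omega,\omega)>0,\ \mathsf g_x^*(\omega,\omega_0)>0\}.$$
It is the connected component of $\{\mathsf g_x^*(\omega,\omega)>0\}$ containing $\omega_0$, so it contains the interior of $C_x^*$. By a) it does not meet the boundary of $C_x^*$. Hence $\mathcal K=\operatorname{int}C_x^*$. If $\mathsf g_x^*$ had a kernel, then $C_x^*$ would contain a line, which Theorem 5.1 excludes. $\square$

When b) holds, the inverse $\mathsf g_x$ of $\mathsf g_x^*$ is a Lorentzian metric on $T_xM$, with closed future cone $C_x$ and norm $\|\cdot\|_x$. It governs the first variation of the time separation.

**Corollary 5.3.** *Assume that the spacetime is infinitesimally Minkowskian and that a) holds a.e. Then for a.e. $x$ the essential range of $y\mapsto\log_xy/\ell(x,y)$ is the whole future unit hyperboloid of $\mathsf g_x$. Moreover, for every good $z$, a.e. $x\ll z$ and a.e. $y\gg x$,*
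$$\lim_{t\downarrow0}\frac{\ell(x,z)-\ell(\gamma_t^{xy},z)}t=\frac{\mathsf g_x(\log_xy,\log_xz)}{\ell(x,z)}.$$

*Proof.* By Theorem 5.1 iii), $\Sigma_x$ is a closed subset of the hyperboloid. For $v$ in the hyperboloid, (5.1) gives $\inf_{\Sigma_x}\mathsf g_x(v,\cdot)=1$. This forces $v\in\Sigma_x$.

The function $f:=-\ell_+(\cdot,z)$ is causal, and $|\mathrm df|\ge1$ a.e. on $I^-(z)$. For a.e. $x\ll z$ we have
$$\mathrm df(x)(\log_xz)=\partial f(x,z)=\ell(x,z)=\|\log_xz\|_x.$$
The equality case of the reverse Cauchy–Schwarz inequality gives $\mathrm df(x)=\mathsf g_x(\log_xz,\cdot)/\ell(x,z)$. We conclude by Theorem 3.5 ii). $\square$

## 6 Examples

**Example 6.1** (The bound on the rank is sharp). Minkowski space of dimension $n=\lfloor N\rfloor$ satisfies Assumptions 2.1 and 2.3 with $K=0$. Any basis of causal linear functions is independent, as one sees from the test plans given by translations. So the rank is $\lfloor N\rfloor$. ∎

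**Example 6.2** (Uniqueness of geodesics cannot be dropped). Let $n\ge2$. Equip $\mathbb R^n$ with the Lebesgue measure and the componentwise order, and put $\ell(x,y):=\min_j(y_j-x_j)$ for $x\le y$. Assumption 2.1 holds. We claim that $\mathsf{TMCP}(0,N)$ holds in both time directions for *every* $N>1$.

Put $\varepsilon:=(N-1)/(n-1)$ and $\mathbf 1:=(1,\dots,1)$. Write $y\gg0$ as $y=r\mathbf 1+w$ with $r=\min_jy_j$. Then
$$\gamma_t:=tr\mathbf 1+t^\varepsilon w$$
is a geodesic from $0$ to $y$. The map $y\mapsto\gamma_t$ is injective and piecewise linear, with Jacobian $t^{1+\varepsilon(n-1)}=t^N$. This gives the first inequality in (2.1). The second follows by the symmetry $x\mapsto-x$.

On the other hand, the $n$ coordinate functions are causal and independent. So the bound $n\le N$ fails, by an arbitrarily large amount.

Monotone functions on $\mathbb R^n$ are a.e. differentiable. The classical chain rule, together with translations in the direction $\mathbf 1$, then gives $|\mathrm df|=\sum_j\partial f/\partial x_j$. This expression is linear in $f$, so (5.3) holds, with a degenerate quadratic form. Hence the parallelogram identity alone does not imply condition a) of Theorem 5.2. ∎
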